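# A negative answer to Serre's question on zero-cycles of degree one in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Serre asked whether a torsor under a smooth connected affine algebraic group has a rational point whenever it has a zero-cycle of degree one. We show that the answer is no over every function field and every local field of characteristic $p>0$. The groups are unipotent of nilpotency class $p$, and the answer is yes for unipotent groups of smaller class. Over $\mathbb F_2(t)$ we give an explicit counterexample of dimension two. The method also answers Külshammer's finiteness question, with arbitrary linear algebraic target, for each finite group.

## 1. Introduction

A variety has a zero-cycle of degree one if and only if it has points over finite extensions whose degrees have greatest common divisor $1$.

**Question (Serre).** Let $G$ be a smooth connected affine algebraic group over a field $k$, and let $X$ be a $G$-torsor. If $X$ has a zero-cycle of degree one, does it have a $k$-point?

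The question goes back to Serre [Se1, §2.4, Question 2]. We use the formulation of [GS]; see also [To, Question 0.2] and [ORS, Question 1.4].

### Previous results

The answer is yes in the following cases, among others:

- commutative groups, by restriction and corestriction;
- all $G$ over number fields (Sansuc [Sa]);
- unitary groups in characteristic $\ne2$ (Bayer-Fluckiger and Lenstra [BL]), and many simply connected or adjoint groups (Black [Bl]);
- reductive groups in characteristic $\neq 2$ with factors of types $A$, $B$, $C$ (Bhaskhar [Bh]), recently extended by Scavia [Sc] to allow factors of type $D$ arising from quadratic forms;
- constant groups over iterated Laurent series fields with algebraically closed coefficient field, under a restriction on the characteristic (Ofek, Reichstein and Scavia [ORS]).

Several variants are known to fail. There are counterexamples for disconnected groups [Se2], for homogeneous spaces with nontrivial stabilisers (Florence [Fl], Parimala [Pa]), and for Totaro's version with zero-cycles of degree $d>1$ (Gordon-Sarney and Suresh [GS]). To my knowledge, no counterexample to the Question itself was known over any field.

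### New results

By a *function field* we mean a finitely generated transcendental extension of an arbitrary field. Examples are $\mathbb F_p(t)$ and $\overline{\mathbb F}_p(t)$.

**Theorem 1.** *Let $k$ be a function field or a local field, of characteristic $p>0$. There are a smooth connected unipotent $k$-group $U$ of nilpotency class $p$ and a $U$-torsor $X$ that has a zero-cycle of degree one but no $k$-point. If $k$ is a global field, $X$ can also be chosen to have points over every completion of $k$.*

We deduce this from a description of all separable extensions that split some nontrivial unipotent torsor.

**Theorem 2.** *Let $k$ be a field of characteristic $p>0$ that is either* (a) *a function field, or* (b) *complete for a discrete valuation. Let $K/k$ be a finite separable extension with Galois closure $L$. The following are equivalent.*

1. *$p$ divides $[L:k]$.*
2. *There are a smooth connected unipotent $k$-group $U$ and a $U$-torsor $X$ with $X(K)\neq\emptyset$ and $X(k)=\emptyset$.*

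*In that case $U$ can be chosen of nilpotency class at most $p$.*

The condition concerns $[L:k]$, so it can hold when $[K:k]$ is prime to $p$. The nilpotency class in Theorem 1 is optimal:

**Proposition 3.** *Over any field of characteristic $p>0$, the Question has a positive answer for smooth unipotent groups of nilpotency class less than $p$.*

Section 8 gives the application to Külshammer's question.

Our groups are unipotent and our fields are imperfect. We do not settle the restriction of Serre's question to reductive groups or to perfect fields.

### Method

The starting point is the method of Thomas [Th, Lemmas 6.3 and 7.4], which builds on Stewart [St]. Thomas filters a nonabelian unipotent radical by *levels*. From the action on each level he compares its nonabelian $H^1$ with that of a smaller unipotent subgroup, and so finds unexpected conjugacies in exceptional groups.

We make such a comparison with a Galois group as the acting group. Our ambient unipotent group has $p$ levels, on which the Galois group permutes the coordinates. The subgroup $U$ is cut out by equations in the first and last levels. A fixed vector in level one trivialises our class over $K$. Over $k$, every such vector meets an obstruction in level $p$ (Section 3). For $p=2$, related phenomena underlie the examples of Cram and of Bate, Martin and Röhrle; see [BMR].

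To keep this obstruction in a *connected* group, we replace the coordinates by points of a filtered ring scheme. Its pieces are connected but have very few rational points (Section 4).

## 2. An explicit surface

This section is independent of the rest. Let $k=\mathbb F_2(t)$. Let $G\subset\mathbb A^4$, with coordinates $(u,y,x,z)$, be defined by
$$u^4+tu=ty^2 .$$
Give it the multiplication
$$(u,y,x,z)(u',y',x',z')=(u+u',\;y+y',\;x+x'+uu'^2,\;z+z'+yu').$$
The defining equation is additive and the correction terms are biadditive. So $G$ is a unipotent group. Put
$$\phi(u,y,x,z)=x^2+tx+tz^2+u^6 .$$
Since $(u+u')^6=u^6+u^4u'^2+u^2u'^4+u'^6$, we get
$$\phi(gg')-\phi(g)-\phi(g')=u'^2(u^4+tu+ty^2)=0 .$$
Thus $\phi:G\to\mathbb G_a$ is a homomorphism.

For $c\in\bar k$, make the change of coordinates
$$y_1=y+u^2/\sqrt t,\qquad z_1=z+(x+u^3+\sqrt c)/\sqrt t .$$
The equations of $\phi^{-1}(c)$ become $u=y_1^2$ and $x=z_1^2$. So each fibre is isomorphic to $\mathbb A^2$ over $\bar k$, and $U=\ker\phi$ is smooth and connected of dimension two. It is a variant of Gabber's noncommutative wound group [CGP, Appendix B].

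The fibre $X=\phi^{-1}(t^2)$ is the $U$-torsor
$$X:\qquad u^4+tu=ty^2,\qquad x^2+tx+t^2+u^6=tz^2 .$$
It has the point $(t^{1/3},0,0,0)$ of degree $3$. It also has the point $(0,0,\zeta t,0)$ of degree $2$, where $\zeta^2+\zeta+1=0$. So it has a zero-cycle of degree one.

Suppose $X$ has a point over $\mathbb F_2((t))$, and let $v$ be the $t$-adic valuation. Each right-hand side is zero or has odd valuation. If $v(u)\le0$, then $v(u^4+tu)=4v(u)$ is even, which is impossible. So $v(u)\geq1$. Write $x=ta$. Then
$$x^2+tx+t^2=t^2(a^2+a+1)$$
has valuation $2+2\min(v(a),0)$, which is even and at most $2$. Adding $u^6$ does not change this valuation, contradicting the second equation.

Hence $X(k)=\emptyset$. The dimension is minimal, since smooth connected affine groups of dimension one are commutative.

## 3. An obstruction in level $p$

Fix a prime $p$ and a finite set $\Omega$ of *letters*. Let $S$ be a commutative $\mathbb F_p$-algebra. Let $A(S)$ be the free associative $S$-algebra on $\Omega$, modulo all words of length greater than $p$. Let $N(S)$ be the multiplicative group of elements
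$$g=1+\sum_{1\le|w|\le p}g_w\,w\in A(S).$$
The coefficients of the words of length $j$ form the $j$-th level. A permutation $\gamma$ of $\Omega$ acts on $N(S)$ by $(\gamma g)_{\gamma w}=g_w$. The map
$$\lambda(g)=\sum_{\omega\in\Omega}g_\omega$$
is a permutation-invariant homomorphism $N(S)\to(S,+)$.

Let $\mathcal C$ be the set of sequences $c=(\omega_i)_{i\in\mathbb Z/p}$ of $p$ distinct letters, taken up to rotation. For $i,j\in\mathbb Z/p$, let $[i,j)$ be the cyclic interval $i,i+1,\dots,j-1$. We take its length between $1$ and $p$, so $[i,i)$ has length $p$. Given $c$, put $w[i,j)=\omega_i\omega_{i+1}\cdots\omega_{j-1}$.

For $i\in I\subseteq\mathbb Z/p$, let $i^+$ be the next element of $I$ in cyclic order. If $I=\{i\}$, then $i^+=i$. Define
$$\nu_c(g)=\sum_{\emptyset\ne I\subseteq\mathbb Z/p}(-1)^{|I|-1}\prod_{i\in I}g_{w[i,i^+)} .\tag{1}$$
For example, if $p=2$ and $c=(a,b)$, then $\nu_c(g)=g_{ab}+g_{ba}-g_ag_b$. The following properties are immediate.

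- **(N1)** In each term of (1), the lengths of the words add up to $p$.
- **(N2)** The terms with $|I|=1$ are the coefficients of the $p$ rotations of $c$. All other terms involve only shorter words.
- **(N3)** $\nu_{\gamma c}(\gamma g)=\nu_c(g)$ for every permutation $\gamma$ of $\Omega$.
- **(N4)** For $a\in S$ and $\omega\in\Omega$, we have $\lambda(1+a\omega)=a$ and $\nu_c(1+a\omega)=0$.

**Lemma 4.** *Each $\nu_c:N(S)\to(S,+)$ is a homomorphism.*

*Proof.* Let $S'$ be the commutative ring $S[\varepsilon_i:i\in\mathbb Z/p]/(\varepsilon_i^2)$, and put $\varepsilon=\prod_i\varepsilon_i$. Index the matrix units $e_{ij}$ of $M_p(S')$ by $\mathbb Z/p$. Send $\omega_i$ to $\varepsilon_ie_{i,i+1}$ and all other letters to $0$. Words of length greater than $p$ map to $0$, so we obtain an algebra homomorphism $\theta:A(S)\to M_p(S')$.

We have $\theta(g)=1+M$, where
$$M_{ij}=g_{w[i,j)}\prod_{h\in[i,j)}\varepsilon_h .$$
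Expanding in principal minors,
$$\det\theta(g)=1+\sum_{I\neq\emptyset}\ \sum_{\pi\in\operatorname{Sym}(I)}\operatorname{sgn}(\pi)\prod_{i\in I}M_{i,\pi(i)} .$$
A term vanishes unless the intervals $[i,\pi(i))$, for $i\in I$, are pairwise disjoint. In that case $[i,\pi(i))$ contains no element of $I$ other than $i$, so $\pi(i)=i^+$ for all $i$. This permutation has sign $(-1)^{|I|-1}$, and its intervals partition $\mathbb Z/p$. Hence
$$\det\theta(g)=1+\nu_c(g)\,\varepsilon .$$
The lemma follows because the determinant is multiplicative and $\varepsilon^2=0$. ∎

**Lemma 5.** *Let $\Gamma\subseteq\operatorname{Sym}(\Omega)$ be transitive, of order divisible by $p$. Let $E$ be a field of characteristic $p$. If $g\in N(E)$ is fixed by $\Gamma$ and $\nu_c(g)=0$ for all $c\in\mathcal C$, then $\lambda(g)=0$.*

*Proof.* Choose $s\in\Gamma$ of order $p$ and a letter $\omega$ moved by $s$. Take $c=(s^i\omega)_{i\in\mathbb Z/p}$. Since $sg=g$, the terms of (1) indexed by $I$ and by $I+1$ are equal. Translation by $\mathbb Z/p$ acts freely on the nonempty proper subsets of $\mathbb Z/p$, so their contributions add up to zero. Only $I=\mathbb Z/p$ remains, and
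$$0=\nu_c(g)=(-1)^{p-1}g_\omega^{\,p}.$$
Thus $g_\omega=0$. By transitivity, all coefficients in level one vanish. ∎

## 4. A filtered ring scheme with few points

Let $k$ be a field of characteristic $p$, let $t\in k^\times$, and let $Q=p^r$ with $r\geq1$. For a commutative $k$-algebra $R$ and a polynomial $f=\sum_l y_lT^l\in R[T]$, put
$$f^*=\sum_l t^l\,y_l^{\,Q}\in R .$$
Both $f\mapsto f^*$ and $f\mapsto f(0)$ are ring homomorphisms $R[T]\to R$. They therefore agree on a subring of $R[T]$. Filter this subring by degree: for $j\ge1$, put
$$V_j(R)=\{f\in R[T]:\ \deg f\le j,\ \ f(0)=f^*\}.$$
Then $V_j$ is a closed subgroup scheme of $\mathbb G_a^{j+1}$, and
$$1\in V_j(R)\subseteq V_{j+1}(R),\qquad V_i(R)\cdot V_j(R)\subseteq V_{i+j}(R).\tag{2}$$

**Lemma 6.** *Over $\bar k$, the group $V_j$ is isomorphic to $\mathbb G_a^j$. In particular, it is smooth and geometrically connected.*

*Proof.* The equation of $V_j$ is $y_0=\sum_{l=0}^jt^ly_l^Q$. Over $\bar k$, replace the coordinate $y_1$ by $u=\sum_l t^{l/Q}y_l$. The equation becomes $y_0=u^Q$. ∎

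The next estimate is of a kind familiar from the theory of wound unipotent groups; compare [Oe].

**Lemma 7.** *Let $v$ be a $\mathbb Z$-valued valuation on a field $F$. Let $b_0,\dots,b_p\in F^\times$ have distinct valuations in $[-m,m]$, where $m\geq1$ is an integer and $Q>2m$. Let $z_0,\dots,z_p\in F$ be not all zero, and put $\mu=\min_iv(z_i)$. If $v(\sum_i b_iz_i^Q)\ge\mu$, then $\mu\geq0$.*

*Proof.* The nonzero terms $b_iz_i^Q$ have valuations that are distinct modulo $Q$. So
$$\mu\le v\Big(\sum_i b_iz_i^Q\Big)=\min_i\big(v(b_i)+Qv(z_i)\big)\le m+Q\mu .$$
Hence $\mu\ge-m/(Q-1)>-1$. ∎

**Proposition 8.** *Let $k$ be as in Theorem 2, and let $L/k$ be a finite Galois extension with group $\Gamma$. Let $\Gamma$ act on $L[T]$ through the coefficients. One can choose $t$ and $Q$ so that there exist*

- *a $\Gamma$-stable subring $B\subseteq L[T]$ containing $V_p(L)$, and*
- *a unital ring homomorphism $\rho$ from $B$ to a finite field $E$,*

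*such that $\rho(\gamma f)=\rho(f)$ for all $\gamma\in\Gamma$ and $f\in B$.*

*Proof.* In each case we first choose $t$ and an integer $m$. We then take $Q=p^r>2m$ with $r$ prime to $|\Gamma|$. The automorphism group of a subfield of $\mathbb F_Q$ has order dividing $r$. So every action of $\Gamma$ on such a field by automorphisms is trivial.

*Case* (a). Choose a subfield $k_0\subset k$ and an element $t\in k$ transcendental over $k_0$, with $k$ finite over $k_0(t)$. Let $F=L\bar k_0$ be the compositum in an algebraic closure of $L$. It is the function field of a smooth projective curve over $\bar k_0$. Put $m=p\,[F:\bar k_0(t)]$.

Let $f=\sum_{l=0}^py_lT^l\in V_p(L)$ be nonzero, and let $v$ be the normalised valuation at a point of the curve. Let $W$ be the $\bar k_0$-span of $1,t,\dots,t^p$. Every nonzero $b\in W$ satisfies $|v(b)|\le m$. The residue field of $v$ is $\bar k_0$, so Gaussian elimination gives a basis $b_0,\dots,b_p$ of $W$ with distinct valuations.

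Since $\bar k_0$ is perfect, we can write $t^l=\sum_ic_{li}^{\,Q}b_i$ with $(c_{li})\in\mathrm{GL}_{p+1}(\bar k_0)$. Put $z_i=\sum_lc_{li}y_l$. Then
$$\min_iv(z_i)=\min_lv(y_l),\qquad \sum_ib_iz_i^Q=f^*=y_0 .$$
Lemma 7 gives $v(y_l)\ge0$ for all $l$. This holds at every point of the curve, so all $y_l$ lie in $\bar k_0$.

As $t$ is transcendental over $\bar k_0$, the equation $y_0=\sum_l t^ly_l^Q$ now forces $y_l=0$ for $l\geq1$ and $y_0^Q=y_0$. Thus
$$V_p(L)=\{a\in L:a^Q=a\}.$$
Take $B$ and $E$ to be this finite field, and $\rho$ to be the identity.

*Case* (b). Let $v$ be the normalised valuation of $L$. It is $\Gamma$-invariant because $k$ is complete. Let $\mathcal O$ be its valuation ring and $\kappa$ its residue field. Let $t$ be a uniformiser of $k$, and put $m=p\,v(t)$.

Lemma 7, with $b_l=t^l$ and $z_l=y_l$, shows that $V_p(L)$ lies in the $\Gamma$-stable ring
$$B=\{f\in\mathcal O[T]:f(0)=f^*\}.$$
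Let $\rho(f)\in\kappa$ be the residue of $f(0)$. This is a $\Gamma$-equivariant ring homomorphism. Reducing the equation $f(0)=f^*$ gives $\rho(f)=\rho(f)^Q$. So $\rho$ takes values in $E=\{a\in\kappa:a^Q=a\}$, on which $\Gamma$ acts trivially. ∎

## 5. Proof of Theorem 2

We first record a standard fact.

**Lemma 9.** *Let $U$ be a smooth unipotent group over a field $k$ of characteristic $p$, and let $X$ be a $U$-torsor. Let $L/k$ be a finite Galois extension with $X(L)\ne\emptyset$. If $D\le\operatorname{Gal}(L/k)$ has order prime to $p$, then $X(L^D)\neq\emptyset$.*

*Proof.* The group $U(L)$ is nilpotent of $p$-power exponent. Its lower central series is $D$-stable, and multiplication by $|D|$ is invertible on each quotient. Induction along the series gives $H^1(D,U(L))=1$. So the principal homogeneous $U(L)$-set $X(L)$ has a $D$-fixed point. ∎

If $p\nmid[L:k]$, Lemma 9 with $D=\operatorname{Gal}(L/k)$ shows that statement 2 of Theorem 2 fails.

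Now assume that $p$ divides the order of $\Gamma=\operatorname{Gal}(L/k)$. Put $\Delta=\operatorname{Gal}(L/K)$ and $\Omega=\Gamma/\Delta$, and let $\omega_0\in\Omega$ be the trivial coset. Since $L$ is the Galois closure of $K$, the transitive action of $\Gamma$ on $\Omega$ is faithful. Choose $t,Q,B,\rho$ as in Proposition 8.

**Step 1: the ambient group.** For a commutative $k$-algebra $R$, put
$$\mathcal G(R)=\{g\in N(R[T]):\ g_w\in V_{|w|}(R)\text{ for all }w\}.$$
By (2), the elements $g-1$ form a nilpotent non-unital subring of $A(R[T])$. So $\mathcal G(R)$ is a group. The functor $\mathcal G$ is represented by the affine scheme $\prod_wV_{|w|}$.

The subgroups
$$\mathcal G(j)=\{g:\ g_w=0\text{ for }1\le|w|<j\},\qquad 1\le j\le p+1,$$
form a central series with quotients $\mathcal G(j)/\mathcal G(j+1)\cong\prod_{|w|=j}V_j$. Hence $\mathcal G$ is unipotent of class at most $p$.

**Step 2: the subgroup and its coset.** By Lemma 4, (N1) and (2), we have a homomorphism of $k$-groups
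$$\varphi=\big(\lambda,(\nu_c)_{c\in\mathcal C}\big):\ \mathcal G\longrightarrow V_1\times V_p^{\mathcal C}.$$
Put $U_0=\ker\varphi$ and $X_0=\varphi^{-1}(1,0)$. By (N4), $X_0$ is the coset $(1+\omega_0)U_0$.

For each $c\in\mathcal C$, choose a word $w_c$ that is a rotation of $c$. By (N2), the coefficient $g_{w_c}$ occurs in $\nu_c$ only as a linear term with coefficient $1$. It occurs in no other component of $\varphi$.

So if we prescribe $\varphi(g)$ and all coefficients except $g_{\omega_0}$ and the $g_{w_c}$, we can solve uniquely, first for $g_{\omega_0}$ and then for each $g_{w_c}$. By (N1) and (2), the solutions lie in $V_1$ and $V_p$ respectively. This works over every $R$. Therefore $U_0$ is isomorphic, as a scheme, to a product of groups $V_j$. By Lemma 6, it is smooth and geometrically connected.

**Step 3: twisting.** The group $\Gamma$ acts on $\mathcal G$ by $k$-automorphisms that permute the letters. By (N3) and the invariance of $\lambda$, it preserves $U_0$ and $X_0$.

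On the base changes to $L$, combine this action with the Galois action. Galois descent for affine schemes gives a $k$-group $U$ and a $U$-torsor $X$ with $U_L=(U_0)_L$ and $X_L=(X_0)_L$. In particular, $U$ is smooth, connected and unipotent of class at most $p$.

For every subgroup $D\le\Gamma$,
$$X(L^D)=\{g\in X_0(L):\ g_{\gamma w}=\gamma(g_w)\text{ for all }\gamma\in D\text{ and all }w\}.\tag{3}$$

**Step 4: a point over $K$.** The subgroup $\Delta$ fixes $\omega_0$. So $1+\omega_0\in X(K)$ by (3).

**Step 5: no point over $k$.** Suppose $g\in X(k)$. All its coefficients lie in $V_p(L)\subseteq B$. Applying $\rho$ to them gives an element $\bar g\in N(E)$. By (3) and the invariance of $\rho$,
$$\bar g_{\gamma w}=\rho(\gamma(g_w))=\rho(g_w)=\bar g_w .$$
So $\bar g$ is fixed by the permutation action of $\Gamma$.

The maps $\lambda$ and $\nu_c$ are polynomials over $\mathbb F_p$ in the coefficients, and $\rho$ is a unital ring homomorphism. Hence $\lambda(\bar g)=1$ and $\nu_c(\bar g)=0$ for all $c$. This contradicts Lemma 5. ∎

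## 6. Proof of Proposition 3

We use the Lazard correspondence ([La]; see also [Kh, Chapter 10]) in the following form. Every nilpotent group $H$ of $p$-power exponent and class less than $p$ carries an abelian group law $+$, with neutral element $1$. This law is respected by all homomorphisms between such groups, and $h+z=hz$ whenever $z$ is central.

Let $Y$ be a right principal homogeneous $H$-set. For $x,y\in Y$, write $x^{-1}y$ for the element of $H$ carrying $x$ to $y$.

*Claim.* If $x_1,\dots,x_n\in Y$ and $p\nmid n$, there is a unique $x\in Y$ with
$$\Sigma(x):=\sum_{i=1}^nx^{-1}x_i=0 .$$

We induct on the class of $H$, the case $H=1$ being trivial. Let $Z$ be the centre of $H$. By induction there is a unique solution $\bar x$ in the $H/Z$-set $Y/Z$, and every solution in $Y$ lies above it. For $x$ above $\bar x$ we have $\Sigma(x)\in Z$, and $\Sigma(xz)=\Sigma(x)-nz$ for $z\in Z$. Multiplication by $n$ is bijective on $Z$, so exactly one $z$ gives a solution. This proves the claim.

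Now let $U$ be smooth and unipotent of class less than $p$, and let $X$ be a $U$-torsor with a zero-cycle of degree one. Then $X$ has a closed point of degree $n$ prime to $p$. Its residue field is separable, so it gives a Galois-stable set $\{x_1,\dots,x_n\}\subset X(k_s)$, where $k_s$ is a separable closure of $k$.

Apply the claim to $H=U(k_s)$ and $Y=X(k_s)$. By uniqueness, the solution is Galois-invariant. It is therefore a $k$-point. ∎

## 7. Proof of Theorem 1

Suppose $K/k$ is a finite separable extension, with Galois closure $L$, such that
$$p\nmid[K:k],\qquad p\mid[L:k].\tag{4}$$
Take $U$ and $X$ from Theorem 2. Then $X(k)=\emptyset$, and $X$ has a point over an extension of degree prime to $p$.

For each prime $\ell\ne p$, apply Lemma 9 to a Sylow $\ell$-subgroup of $\operatorname{Gal}(L/k)$. This gives a point over an extension of degree prime to $\ell$. So $X$ has a zero-cycle of degree one. By Proposition 3, the class of $U$ is exactly $p$.

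It remains to choose $K$.

**Function fields.** Every function field is Hilbertian [FJ, Theorem 13.4.2]. So $k$ has a Galois extension with group $S_{p+1}$. The fixed field $K$ of a point stabiliser has degree $p+1$ and satisfies (4).

**Local and global fields.** Let $\mathbb F_q$ be the full constant field of $k$. Choose a prime $\ell$ dividing $1+q+\dots+q^{p-1}$. This integer is $1$ modulo $p$, so $\ell\ne p$. If $q\equiv1\pmod\ell$, the same integer would be $p$ modulo $\ell$, which is impossible. So $q$ has order exactly $p$ modulo $\ell$.

If $a\in k$ is not an $\ell$-th power, then $K=k(a^{1/\ell})$ has degree $\ell$. Its Galois closure contains $k(\mu_\ell)$, which has degree $p$. Thus (4) holds. For local $k$, take $a$ to be a uniformiser.

**Local points over a global field.** Choose two distinct places of $k$ whose degrees are divisible by $p$. For instance, take two places that split completely in $k\mathbb F_{q^p}$. Consider the functions with divisor supported on these two places. Modulo $\mathbb F_q^\times$ they form an infinite cyclic group, by finiteness of the class number. Let $a$ represent a generator.

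Then $a$ is not an $\ell$-th power in $k$, since an $\ell$-th root would lie in the same group of functions. Construct $X$ from $K=k(a^{1/\ell})$, and let $v$ be any place of $k$.

- If $p\mid\deg v$, then $\mu_\ell\subset k_v$. So $k_v(a^{1/\ell})$ is Galois over $k_v$ of degree $1$ or $\ell$. It contains a copy of $K$, and Lemma 9 gives $X(k_v)\ne\emptyset$.
- If $p\nmid\deg v$, then $a$ is a unit at $v$ and $\ell\nmid q^{\deg v}-1$. By Hensel's lemma, $a$ is an $\ell$-th power in $k_v$. So $K$ embeds in $k_v$, and again $X(k_v)\neq\emptyset$. ∎

**Remark.** Over number fields, the Brauer–Manin obstruction given by everywhere locally constant Brauer classes is the only obstruction to the Hasse principle for torsors under connected linear groups [Sa]. Theorem 1 shows that this statement fails over every global function field. Indeed, suppose $\alpha\in\operatorname{Br}X$ restricts to a constant class $c_v\in\operatorname{Br}k_v$ at each place. Evaluating $\alpha$ on a zero-cycle of degree one gives a class in $\operatorname{Br}k$ with localisations $c_v$. Hence $\sum_v\operatorname{inv}_v(c_v)=0$, although $X(k)=\emptyset$.

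## 8. Külshammer's question

Let $k$ now be algebraically closed of characteristic $p>0$. Let $\Gamma$ be a finite group with Sylow $p$-subgroup $P$, and let $G$ be a linear algebraic $k$-group, not necessarily connected. Külshammer [Kü] asked whether the homomorphisms $\Gamma\to G$ with a given restriction to $P$ fall into finitely many $G$-conjugacy classes.

Slodowy proved this for connected reductive $G$ in good characteristic. Counterexamples for particular groups $\Gamma$, all with $p=2$, are due to Cram, to Bate, Martin and Röhrle, and to Uchiyama; see [BMR] and [LM]. The problem of finding examples like Cram's in odd characteristic is raised in [BMR, §2].

**Corollary 10.** *For a given $\Gamma$, Külshammer's question has a positive answer for every $G$ if and only if $P$ is normal in $\Gamma$.*

*Proof.* Suppose $P$ is not normal. Then $\Gamma$ acts on $\Omega=\Gamma/P$ through a transitive group of order divisible by $p$. Let $H\subset N(k)$ be the common kernel of $\lambda$ and all the $\nu_c$. Put
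$$G=H\rtimes\Gamma\subset N(k)\rtimes\Gamma .$$
Let $\omega_0$ be the trivial coset. For $a\in k$, put $g_a=1+a\omega_0$ and $\sigma_a(\gamma)=g_a^{-1}\gamma g_a$.

By (N4) and Lemma 4, $\sigma_a$ takes values in $G$. Since $P$ fixes $g_a$, all the $\sigma_a$ agree on $P$. If $\sigma_b=h^{-1}\sigma_ah$ with $h\in H$, then $g=g_ahg_b^{-1}$ is fixed by $\Gamma$. It satisfies $\lambda(g)=a-b$ and $\nu_c(g)=0$ for all $c$. Lemma 5 gives $a=b$. As $[G:H]$ is finite, the $\sigma_a$ lie in infinitely many $G$-classes.

The converse is standard. If $P$ is normal, write $\Gamma=P\rtimes D$ with $p\nmid|D|$. An extension to $\Gamma$ of $\sigma:P\to G$ is determined by its restriction to $D$, which takes values in $M=N_G(\sigma(P))$. The group $H^1(D,\operatorname{Lie}M)$ vanishes for every homomorphism $D\to M$. So the $M$-orbits on $\operatorname{Hom}(D,M)$ are open, and hence finite in number. The centraliser $C_G(\sigma(P))$ has finite index in $M$, so it also has finitely many orbits. ∎
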